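# Logarithmic Law for the Néel Temperature of the Anisotropic Spin-1/2 Heisenberg Antiferromagnet on the Square Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin-1/2 Heisenberg antiferromagnet on the square lattice with a small easy-axis anisotropy $\Delta$. We prove that it has Néel order at all temperatures below $c/\ln(1/\Delta)$ and no Néel order above $C/\ln(1/\Delta)$. The upper bound, which also holds for the ferromagnet, comes from a rigorous real-space renormalization of the spin current. The lower bound comes from a contour argument, with the recent computer-assisted proof of order in the isotropic ground state as input. The disordered phase that approximate renormalization schemes find at small $\Delta$ and low temperature therefore does not exist.

## I. Introduction

Many layered magnets, including the parent compounds of the cuprate superconductors, are close to the square-lattice Heisenberg antiferromagnet. An isotropic layer cannot order at positive temperature [1]. It is natural to ask how much anisotropy is needed to order it, and at what temperature.

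We consider the Hamiltonian

$$H=\pm\sum_{\langle x,y\rangle}\left[(1-\Delta)(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y)+\sigma^3_x\sigma^3_y\right],\qquad 0\le\Delta\le1, \tag{1}$$

on a square torus $\Lambda$ of even side. The $\sigma^a_x$ are Pauli matrices, the upper sign gives the antiferromagnet, and $\beta=1/T$.

Branco and de Sousa [2] studied this model with two approximate real-space renormalization groups. They found a reentrant critical line that reaches $T=0$ at $\Delta_c=0.29$ or $0.199$, depending on the scheme, and no order at small $\Delta$. Simulations indicate instead that $\Delta_c=0$ [3]. Field theory predicts an isotropic correlation length $\xi$ exponential in $\beta$ [4], and the crossover condition $\Delta\xi^2\sim1$ then suggests

$$T_N\asymp 1/\ln(1/\Delta). \tag{2}$$

Rigorous results have fallen short of (2). Order at $T>0$ is known for the antiferromagnet with strong anisotropy [5] and for the ferromagnet with any $\Delta>0$ [6]. Ground-state order of the antiferromagnet was long known only for $\Delta\ge0.32$ [7]. Chadha et al. [8] recently proved it at $\Delta=0$ and on a grid of other values. Mishra and Senthilkumar [9] extended the isotropic result to all translation-invariant states of minimal energy.

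An upper bound in (2) must use the non-Abelian symmetry, since the analogous statement is not expected for two-component spins. For *classical* Heisenberg spins, exponential decay at all temperatures was proved in Refs. [10,11]. Pei [12] deduced that the classical ordering temperature is at most $C/\sqrt{\ln(1/\Delta)}$. He obtained the logarithmic rate for classical spins with four or more components, conditionally on a stiffness iteration for the $O(4)$ model.

Here we prove both bounds in (2) for the quantum model. The idea of accumulating the effect of noncommuting rotations over many scales is due to Ref. [10], and the use of local Ward identities is much older [13]. Our main new tool replaces the spin current by an equivalent current of smaller variance, in a form that can be iterated.

Section II constructs this transformation. Section III states and proves the two bounds, and Section IV summarizes them.

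## II. Formalism

Distances are measured in the maximum norm, and $\Lambda_r(z)$ is the square of radius $r$ about $z$. For an oriented bond $e=(x,y)$ we write $df(e)=f(y)-f(x)$. We put $A\circ B=(AB+BA)/2$. The letters $C,c$ denote positive absolute constants that may change from line to line.

### A. Clusters

We use the loop representation [14], with extra bonds for the anisotropy [15]. For the antiferromagnet, rotate the odd sublattice by $\pi$ about axis 2. Up to a constant,

$$-H=\sum_e\left[2(1-\Delta)R_e+2\Delta I_e\right],\qquad I_e=\tfrac12(1+\sigma^3_x\sigma^3_y),$$

where $R_e=\frac12(1+\sigma^1_x\sigma^1_y\mp\sigma^2_x\sigma^2_y+\sigma^3_x\sigma^3_y)$. Thus $R_e=\sum_{s,s'}|ss\rangle\langle s's'|$ for the antiferromagnet, and $R_e$ exchanges the two spins for the ferromagnet.

Expanding $\mathrm{Tr}\,e^{-\beta H}$ places marks on the bonds at times in $[0,\beta)$. An $R$-mark cuts two time lines and reconnects them across the bond. An $I$-mark ties them together. The connected components are called clusters. The eigenvalue $\phi_x(\tau)=\pm1$ of $\sigma^3_x$ is constant on each cluster, so the marks have weight $2^{\#\text{clusters}}$. Let $\mathbb P,\mathbb E$ refer to the joint law of marks and spins.

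Adding a mark changes the number of clusters by at most one. The marks are therefore dominated by Poisson processes of rates $4(1-\Delta)$ and $4\Delta$ [16]. Writing $x\leftrightarrow y$ when $(x,0)$ and $(y,0)$ share a cluster, we have

$$|\langle\sigma^a_x\sigma^a_y\rangle|\le\mathbb P(x\leftrightarrow y),\qquad \mathbb P(x_i\leftrightarrow y_i\ \forall i)\le\Big|\Big\langle\prod_i\sigma^3_{x_i}\sigma^3_{y_i}\Big\rangle\Big|. \tag{3}$$

These facts persist if the $I$-terms are deleted on some bonds.

### B. Currents

We return to the unrotated frame. Put

$$\bar\beta=\max(\beta,\beta_0),\qquad \ell_0=\lceil e^{\bar\beta}\rceil,\qquad \eta=\exp(-e^{\bar\beta/2}),$$

where $\beta_0$ is a large absolute constant, chosen last. Let $\Omega$ be a square with $|\Omega|\le e^{\bar\beta^2}$. Let $\omega$ be the Gibbs state of a Hamiltonian $H'$ obtained by deleting the $I$-terms on a set of bonds that includes all bonds of $\Omega$. Then $H'$ is isotropic in $\Omega$.

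Define $\mathcal DA=\frac{\beta}{2}i[A,H']$ and $\Theta=2\tan\mathcal D$. Comparing matrix elements in an energy eigenbasis gives the identity underlying quantum belief propagation [17]:

$$\omega(i[A,F])=\omega(\Theta A\circ F). \tag{4}$$

With $\mathcal R_n^\pm=(\pi n\mp\mathcal D)^{-1}=\int_0^\infty e^{-\pi nt}e^{\pm t\mathcal D}dt$, partial fractions give

$$\Theta=4\mathcal D\sum_{n\ge1}\mathcal R^+_{n-1/2}\mathcal R^-_{n-1/2},\qquad \mathcal C:=\mathcal D\cot\mathcal D=1-2\mathcal D^2\sum_{n\ge1}\mathcal R^+_n\mathcal R^-_n. \tag{5}$$

These maps are quasi-local. If $A$ is supported in $X$, the Lieb–Robinson bound [18] shows that deleting bonds farther than $r$ from $X$ changes $e^{t\mathcal D}A$ by at most

$$C|X|\|A\|\min(1,e^{C\beta|t|-r})\le C|X|\|A\|e^{|t|-2\mu r},\qquad \mu=c/\bar\beta. \tag{6}$$

The factor $e^{|t|}$ is integrable against every kernel in (5).

Call an operator $N$ in $\Omega$ *null with error $\theta$* if there are finitely many operators $E_i,E_i'$, supported within distance $r_i$ of $\Omega$, such that

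$$\omega(NF)=\sum_i\omega(E_iFE_i')\ \text{ for all $F$ supported outside }\Omega,\qquad \sum_i\|E_i\|\|E_i'\|e^{\mu r_i}\le\theta. \tag{7}$$

Errors add under sums and are unchanged under adjoints. Any $N$ is null with error $\|N\|$. We write $A\equiv B$ if $A-B$ is null, and $A\preceq B$ if $A-B\le N$ for a Hermitian null $N$, with the error specified in each case.

Suppose $Y\subset\Omega$ contains the $\ell_0$-neighborhood of the support of $A$, and let $\Theta_Y$ be formed from the bonds of $Y$ only. For $F$ in $\Omega$,

$$i[A,F]\equiv\Theta_YA\circ F\quad\text{with error }\eta\|A\|\|F\|. \tag{8}$$

To see this, apply (4) to the product of $F$ with an outside operator. Write $\Theta A-\Theta_YA$ as a telescoping sum over the $r$-neighborhoods of $\Omega$. By (5) and (6), the error is at most $(\bar\beta|\Omega|)^Ce^{-\mu\ell_0}\|A\|\|F\|$.

Let $S^a(f)=\frac12\sum_xf(x)\sigma^a_x$ and $\delta^a_f=i[S^a(f),\cdot\,]$, and write $\delta^a$ when $f=1$. A *vector* is a triple of operators with $\delta^aV^b=-\epsilon_{abc}V^c$; repeated spin indices are summed. Cross products of vectors are vectors, and every vector satisfies

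$$\delta^aV^a=0. \tag{9}$$

An *$r$-bump* is a real function supported in a square $\Lambda_r(z)$ with $|df|\le1/r$.

**Definition.** An *$(\ell,\kappa,M)$-current* is a family of Hermitian vectors $j_e$, of norm at most $M$ and supported within distance $\ell$ of $e$, such that $D(f)=\sum_edf(e)j_e$ has two properties.

- **(W)** If $F$ lies at distance more than $\ell$ from all bonds with $df\ne0$, then $D^a(f)F\equiv\delta^a_fF$, with error $M\eta\|f\|_\infty\|F\|$.
- **(V)** If $f$ is an $r$-bump with $r\ge\ell$, and $P\ge0$ lies at distance more than $3\ell$ from its square, then $|D(f)|^2P\preceq\kappa P$, with error $M\eta\|P\|$.

Here $|D|^2=D^aD^a$ and all operators lie in $\Omega$. The support of $f$, or its square in (V), is required to be more than $3\ell$ from the complement of $\Omega$.

The number $\kappa$ plays the role of a running stiffness.

**Lemma 1.** There is an $(\ell_0,C\bar\beta,(\bar\beta|\Omega|)^C)$-current.

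*Proof.* Isotropy gives $2\mathcal DS^a(f)=\beta\sum_edf(e)\,i[\sigma^a_y/2,H'_e]$, where $H'_e$ is the term of $H'$ on $e=(x,y)$. Define $j_e^a$ by applying $\beta\tan\mathcal D/\mathcal D$ to $i[\sigma^a_y/2,H'_e]$, using only the bonds within $\ell_0$ of $e$. This is a vector, and (W) follows from (6) and (8).

For (V), take $Y=\Lambda_{r+3\ell_0}(z)$ and form all maps with the bonds of $Y$. Put $X=S^a(f)$ and $\langle A,B\rangle=(A\circ B)P$. Consider operators built from $X$ by boundedly many products and applications of $\mathcal D,\Theta,\mathcal C,\mathcal R_n^\pm$. By (6), they can be approximated within distance $\ell_0$ of $\Lambda_r(z)$. For such operators, (8) gives

$$\langle\Theta A,B\rangle\equiv i[A,B]P. \tag{10}$$

The error is at most $(\bar\beta|\Omega|)^C\eta\|P\|$, with an extra factor $C/n$ for each $\mathcal R_n^\pm$ used.

Take $B=1$ and replace $A$ by $\mathcal CA$. Since $\Theta\mathcal C=2\mathcal D$, we get $(\mathcal DA)P\equiv0$. As $\mathcal D$ is a derivation, this implies

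$$\langle\mathcal DA,B\rangle\equiv-\langle A,\mathcal DB\rangle,\qquad \langle A,\mathcal R_n^-B\rangle\equiv\langle\mathcal R_n^+A,B\rangle .$$

Now let $A=\Theta X$. By (5), with errors summable in $n$,

$$\langle A,\mathcal CA\rangle\equiv A^2P+2\sum_n(\mathcal R_n^+\mathcal DA)^2P\ \ge\ A^2P.$$

On the other hand, (10) gives

$$\langle A,\mathcal CA\rangle=\langle\Theta X,2\mathcal DX\rangle\equiv\beta[X,[H',X]]P\le C\beta\sum_edf(e)^2\,P\le C\beta P.$$

Finally, (6) allows us to replace $A$ by $D^a(f)$. ∎

### C. The renormalization step

**Proposition 2.** Given an $(\ell,\kappa,M)$-current with $M\ge2$ and an integer $n\ge1$, there is a current with parameters

$$\ell'=200^{n+1}\ell,\qquad \kappa'=C_0\kappa^2/n,\qquad M'=(M|\Omega|)^{C_0},$$

where $C_0\ge1$ is absolute.

*Proof.* Put $D_x=D(\mathbf 1_{\{x\}})$. For a finitely supported real kernel $G$, define the Hermitian vector

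$$Q[G]^c=\tfrac12\epsilon_{abc}\sum_{x,y}G(x,y)\,D^a_x\circ D^b_y=\tfrac12\epsilon_{abc}\sum_ej^a_e\circ D^b(g_e), \tag{11}$$

where $g_e(y)$ is the increment of $G(\cdot,y)$ along $e$.

For $r=200^i\ell$ and $p\in r\mathbb Z^2$, let $\chi_p(x)=\prod_{k=1,2}(1-|x_k-p_k|/r)_+$. These $r$-bumps form a partition of unity. Set

$$\gamma_r(x,y)=\sum_{|p-p'|\le10r}\chi_p(x)\chi_{p'}(y),\qquad Q_r(u)=Q\big[(u(x)-u(y))\gamma_r(x,y)\big].$$

The cutoff $\gamma_r$ equals 1 for $|x-y|\le8r$ and vanishes for $|x-y|\ge12r$. Summing $du$ along a fixed monotone path from $y$ to $x$ gives $Q_r(u)=\sum_edu(e)j_e^{(r)}$, with vectors $j^{(r)}_e$ supported within $14r$ of $e$. The new current is defined by

$$D'(u)=\frac1n\sum_{i=0}^{n-1}Q_{200^i\ell}(u).$$

Every test function below is supported within $\ell'$ of the support of $u$. It therefore stays more than $3\ell$ from the complement of $\Omega$ and from the operator $P$ in (V).

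*Step 1: each $Q_r$ satisfies (W).* Let $F$ be farther than $\ell'$ from the bonds with $du\neq0$. The function $g_e$ equals $du(e)$ near $e$ and vanishes near $F$. Apply (W) to $j_e^aF$:

$$Q^c_r(u)F\equiv\tfrac12\sum_edu(e)\,\epsilon_{abc}(\delta^bj^a_e)F=D^c(u)F\equiv\delta^c_uF.$$

*Step 2: different scales are orthogonal.* From now on, $u$ is an $L$-bump with $L\ge\ell'$, and $P$ is as in (V) for the range $\ell'$. Let $V$ be a vector supported in $\Lambda_\rho(z)$, where $\ell\le\rho\le r/10$ and $z$ is within $\rho$ of the support of $u$. We claim that

$$Q_r(u)\cdot V\,P\equiv0. \tag{12}$$

Let $\pi$ send every point of $K=\Lambda_{3\rho}(z)$ to $z$ and fix all other points. Split the kernel $G$ of $Q_r(u)$ into

$$G_1=G(x,y)-G(\pi x,y),\quad G_2=G(\pi x,y)-G(\pi x,\pi y),\quad G_3=G(\pi x,\pi y).$$

The kernel $G_1$ vanishes unless $x\in K$, and then $G_1(x,\cdot)$ is constant on $\Lambda_{7r}(z)$. By (W), the term with a given $x$ is equivalent to a multiple of $\epsilon_{abc}\delta^b(D^a_xV^c)P$. This vanishes by (9), applied to $D_x\times V$. The same argument, with $x$ and $y$ exchanged, treats $G_2$.

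For $G_3$, put $v=u\circ\pi$. The function $g_e$ equals $dv(e)$ near $e$ and is constant on $K$. Applying (W) to $j^a_eV^cP$ gives

$$Q[G_3]\cdot V\,P\equiv\big[D(v)-D(G_3(\cdot,z))\big]\cdot V\,P.$$

Both $v$ and $G_3(\cdot,z)$ are constant on $K$. One more use of (W) turns the right side into a multiple of $(\delta^aV^a)P=0$. This proves (12).

Taking $V=j_e^{(r')}$ and summing over $e$, we obtain

$$Q_r(u)\cdot Q_{r'}(u)\,P\equiv0\qquad(r'\le r/200), \tag{13}$$

together with the adjoint relation.

*Step 3: each scale has variance $O(\kappa^2)$.* Let $W=Q_{200r}(u)-Q_r(u)$. In each variable, $\gamma_{200r}$ is bilinear on the cells of $r\mathbb Z^2$. Hence

$$\gamma_{200r}-\gamma_r=\sum_{p,p'}c_{pp'}\chi_p(x)\chi_{p'}(y),$$

where $|c_{pp'}|\le1$ and $c_{pp'}=0$ unless $10r<|p-p'|<2400r$. In the term $(p,p')$, replace $u$ by $\tilde u=u-u(p)$. Both $\tilde u\chi_p$ and $\tilde u\chi_{p'}$ are $Cr/L$ times $r$-bumps, and both vanish unless $p$ is within $Cr$ of the support of $u$. Therefore

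$$W=\frac{Cr}{L}\sum_iW_i,\qquad W_i=D(f_i)\times D(f_i').$$

There are at most $C(L/r)^2$ terms. The $r$-bumps $f_i,f_i'$ have centers more than $10r$ apart, and each grid point is a center for boundedly many terms.

Suppose both centers of term $i$ are more than $10r$ from both centers of term $k$. Then (W), applied with $f_i$, gives $W_i\cdot W_kP\equiv0$. For each $i$ only boundedly many $k$ remain, and for them we use $W_i\cdot W_k+W_k\cdot W_i\le|W_i|^2+|W_k|^2$. Two applications of (V) give

$$|W_i|^2P\le2|D(f_i)|^2|D(f_i')|^2P\preceq2\kappa^2P.$$

Thus $|W|^2P\preceq C\kappa^2P$. By (13),

$$|Q_r(u)|^2P\le\big(|Q_r(u)|^2+|Q_{200r}(u)|^2\big)P\equiv|W|^2P\preceq C\kappa^2P.$$

Using (13) once more, we find $|D'(u)|^2P\preceq C\kappa^2P/n$.

It remains to bound the errors. We used (W) and (V) at most $|\Omega|^C$ times. In each use, the given $F$ or $P$ was multiplied by at most three currents, with coefficients bounded by $|\Omega|^C$ when $\|u\|_\infty\le2$. This gives the stated $M'$. ∎

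A single step would need $n\sim\beta^2$ to make $\kappa$ small. Iteration does better, because each halving of $\kappa$ makes the next one cheaper.

**Corollary 3.** There is an $(\ell_*,e^{-\bar\beta^2},M_*)$-current with $\ell_0\le\ell_*\le e^{C\bar\beta}$ and $M_*\le\exp(\bar\beta^C)$. The range $\ell_*$ does not depend on $\Omega$.

*Proof.* Start from Lemma 1. While $C_0\kappa>1/2$, choose $n=\lceil2C_0\kappa\rceil$, which at least halves $\kappa$. This takes $O(\ln\bar\beta)$ steps, and the values of $n$ sum to $O(\bar\beta)$. Afterwards choose $n=1$, so that each step squares $C_0\kappa$. Another $O(\ln\bar\beta)$ steps give $\kappa\le e^{-\bar\beta^2}$. Each step multiplies $\ln(M|\Omega|)$ by at most a constant. ∎

## III. Results

For a set of sites $B$, let $\mathbf M_B=|B|^{-1}\sum_{x\in B}(-1)^{x_1+x_2}\boldsymbol\sigma_x$ be the staggered magnetization.

**Theorem.** There are positive absolute constants $C,c,\Delta_0$ with the following properties.

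(a) Let $\beta>0$ and $\xi=e^{C(1+\beta)}$. For either sign in (1), every $0\le\Delta\le1/\xi$, every even torus and each $a=1,2,3$,

$$|\langle\sigma^a_x\sigma^a_y\rangle|\le3\exp\left[-(|x-y|/\xi)^{1/4}\right].$$

(b) For the antiferromagnet with $0<\Delta\le\Delta_0$ and $0<T\le c/\ln(1/\Delta)$,

$$\langle(M^3_\Lambda)^2\rangle\ge10^{-4}$$

on all sufficiently large tori whose side is a power of two.

For small $\Delta$, part (a) applies whenever $T\ge2C/\ln(1/\Delta)$. Every boundary between ordered and disordered temperatures thus obeys

$$\frac{c}{\ln(1/\Delta)}\le T_N\le\frac{2C}{\ln(1/\Delta)}.$$

### A. The disordered region

Put $s=20\ell_*$. A family of disjoint squares $\Omega_i=\Lambda_{3s}(z_i)$ is *sparse* if, for every $r$, at most $r/s$ other squares lie within distance $r$ of any one of them.

**Lemma 4.** Delete the $I$-terms in $n$ sparse squares. If $|x_i-z_i|\le s$ and $|y_i-z_i|=2s$, then the operators $O_i=\sigma^3_{x_i}\sigma^3_{y_i}$ satisfy

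$$\Big|\omega\Big(\prod_iO_i\Big)\Big|\le(3e^{-\bar\beta^2/2})^n.$$

*Proof.* Let $u_i$ equal 1 on $\Lambda_{2\ell_*}(x_i)$ and fall linearly to zero at distance $4\ell_*$. Put $D_i=D^1(u_i)$, using Corollary 3. Since $u_i/2$ is a bump,

$$O_i\equiv-D_i\sigma^2_{x_i}\sigma^3_{y_i},\qquad D_i^2\preceq4e^{-\bar\beta^2}.$$

Including one further $n=1$ step in the construction of Corollary 3 replaces the last bound by $\kappa:=e^{-\bar\beta^2}$. Enlarge $M_*$ so that $\|D_i\|\le M_*$ and both errors are at most $M_*\eta$. For large $\beta_0$,

$$M_*\eta\le\kappa,\qquad M_*^2/\kappa\le e^{\mu s}. \tag{14}$$

We first show by induction that $\omega(\prod_{i\in I}D_i^2)\le(2\kappa)^{|I|}$. Bound one factor by $\kappa+N$, and expand the term containing $N$ by (7). A term of range $r$ touches $m\le r/s$ other squares. The product over the untouched squares is positive and commutes with all remaining factors. The term is therefore at most

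$$\|E\|\|E'\|M_*^{2m}(2\kappa)^{|I|-1-m}\le\|E\|\|E'\|e^{\mu r}(2\kappa)^{|I|-1}.$$

By (14), these terms sum to at most $\kappa(2\kappa)^{|I|-1}$, which closes the induction.

Now put $q=\sqrt{2\kappa}$. Let $I,I'$ be disjoint, and let $F$ be supported off the squares in $I$ and off the supports of $D_k$, $k\in I'$. We claim that

$$\Big|\omega\Big(\prod_{i\in I}O_i\prod_{k\in I'}D_k\,F\Big)\Big|\le2^{|I|}q^{|I|+|I'|}\|F\|.$$

For $I=\emptyset$, this follows from Cauchy–Schwarz and the first bound. Otherwise write one $O_i$ as $-D_i\sigma^2_{x_i}\sigma^3_{y_i}+N$, and induct on $|I|$. The main term contributes at most half of the claimed bound. In each term of (7), absorb $E,E'$ and the factors in the touched squares into $F$. This costs at most $\|E\|\|E'\|(M_*/q)^m$, so by (14) these terms contribute at most the other half. The lemma follows because $2q\le3\sqrt\kappa$. ∎

*Proof of part (a).* Put $s_k=10^ks$. Let $\mathcal A_k(z)$ be the event that some cluster meets both $\Lambda_{s_k}(z)$ and the complement of $\Lambda_{2s_k}(z)$. We first show that, for $n$ sparse squares,

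$$\mathbb P\Big(\bigcap_i\mathcal A_0(z_i)\Big)\le(2\sqrt\varepsilon)^n,\qquad \varepsilon=\max\left\{8\Delta\beta|\Omega|,\ 3|\Omega|^2e^{32\beta-\bar\beta^2/2}\right\}. \tag{15}$$

Since $|\Omega|\le e^{C\bar\beta}$, we can make $\varepsilon$ smaller than any prescribed constant by taking $\beta_0$ large and $\Delta\le e^{-C'\bar\beta}$.

Fix the set $I$ of squares that contain no $I$-mark; there are $2^n$ choices. If $|I|\le n/2$, Poisson domination bounds the contribution by $\varepsilon^{n/2}$. Otherwise, condition on the absence of $I$-marks in these squares. This amounts to deleting their $I$-terms.

In each of them, $\mathcal A_0(z_i)$ provides a segment of a loop between sites $x_i,y_i$ as in Lemma 4. There are at most $|\Omega|^2$ choices of the pair. Take the segment from its last departure from $x_i$ to its first arrival at $y_i$. It uses exactly one mark at each of these two sites. Deleting all other marks at $x_i$ and $y_i$ preserves the segment and produces $x_i\leftrightarrow y_i$.

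The deleted marks lie on eight bonds per square. They have intensity at most 2, and each changes the weight by a factor of at most 2. Summing over them costs at most $e^{32\beta}$ per square. Equation (3) and Lemma 4 now bound the contribution by $\varepsilon^{|I|}$, which proves (15).

We finish with the binary-tree argument of Ref. [19]. If $\mathcal A_{k+1}(z)$ occurs, so do $\mathcal A_k(z')$ and $\mathcal A_k(z'')$ for some $z',z''\in z+s_k\mathbb Z^2$ at distances $s_{k+1}$ and $2s_{k+1}$ from $z$. There are $80\cdot160$ choices. Iterating from level $k$ gives $2^k$ leaves, in at most $12800^{2^k}$ ways.

Descendants of a point of level $j$ lie within $20s_j/9$ of it. So the squares of two leaves that separate at level $j+1$ are at least $4s_j$ apart. Each leaf has $2^j$ such partners, and hence the family is sparse. For small $\varepsilon$, (15) gives $\mathbb P(\mathcal A_k(z))\le\exp(-2^k)$.

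If $100s_k\le|x-y|$, then $x\leftrightarrow y$ implies $\mathcal A_k(x)$, and the construction does not wrap around the torus. The largest such $k$ has $2^k\ge(|x-y|/1000s)^{1/4}$. If there is no such $k$, the asserted bound is trivial. Part (a) follows from (3). ∎

### B. The ordered region

We use the following ground-state result, which rests on a computer-assisted proof.

**Input** (Ref. [8], extended in Ref. [9], Corollary 1.3). Take any translation-invariant state of the isotropic antiferromagnet on $\mathbb Z^2$ with minimal energy density. Average it over spin rotations, lattice symmetries and time reversal. Then the spectral measure of $\frac14\langle\sigma^1_0\sigma^1_x\rangle$ has weight at least $0.00076$ at $(\pi,\pi)$.

The averaging does not affect the limit of $\langle|\mathbf M_B|^2\rangle$ along large squares. Every such state therefore satisfies

$$\lim_{B\uparrow\mathbb Z^2}\langle|\mathbf M_B|^2\rangle\ge12\times0.00076>0.009. \tag{16}$$

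We estimate contours by infrared bounds, following the idea of Bricmont and Fontaine for classical spins [20]. We work in the rotated frame, where $M^1_B$ and $M^3_B$ are plain averages.

Tile the torus by *blocks* $B$ of side $L$, the least power of two with $L\ge\max(1/\Delta,\beta)$. Tile the blocks by *cells* $K$ whose side $w\ge2$ is a fixed power of two. Write $m_B(\tau)$ and $m_K(\tau)$ for the averages of $\phi(\tau)$, and $\mathrm{av}$ for the average over $\tau\in[0,\beta)$ and $K\subset B$. Define

$$A_B=\mathrm{av}\,m_K(\tau)^2,$$

$$U_B=3\,\mathrm{av}\big[m_K(\tau)-m_B(\tau)\big]^2+3\,\mathrm{av}\big[m_B(\tau)-m_B(0)\big]^2+3\sum_{B'\sim B}\big[m_B(0)-m_{B'}(0)\big]^2,$$

where $B'$ runs over the four neighbors of $B$. Below, $\Gamma$ is an arbitrary set of blocks and $\beta\ge1$.

**Lemma 5.** If $\lambda>0$ and $C\lambda T\ln L\le1$, then

$$\mathbb E\exp\Big(2\lambda\sum_{B\in\Gamma}U_B\Big)\le\exp\left[C\lambda|\Gamma|\,(w^{-1}+T\ln L)\right].$$

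*Proof.* For every real bond field $h$, Gaussian domination [21] states that

$$\mathrm{Tr}\,e^{-\beta H+\beta(h,d\sigma^3)}\le e^{\beta\|h\|^2/2}\,\mathrm{Tr}\,e^{-\beta H}.$$

Hölder's inequality for traces then gives, for $0<t\le\beta$,

$$\mathbb E\exp\Big[\frac1t\int_0^t(h,d\phi(\tau))\,d\tau\Big]\le e^{\|h\|^2/2t}. \tag{17}$$

For every real site field $g$ we also have

$$\mathbb E\,e^{(g,\phi(\tau)-\phi(0))}\le e^{C(1+\tau)\|g\|^2}. \tag{18}$$

Indeed, the sites with $|g_x|>1$ contribute at most $2\|g\|^2$ to the exponent, so we may assume $|g|\le1$. The left side is $\mathrm{Tr}(e^{-(\beta-\tau)H}e^{-\tau H_g})/\mathrm{Tr}\,e^{-\beta H}$, with $H_g=e^{(g,\sigma^3)}He^{-(g,\sigma^3)}$. As in Ref. [22], the Hermitian part of $H_g$ differs from $H$ by at most $C\|g\|^2$. Hölder's inequality and the Schatten-norm bound $\|e^A\|_p\le\|e^{\mathrm{Re}A}\|_p$ [23] give (18).

Suppose now that $g=d^*h$, with $\|g\|\le Cy$ and $\|h\|\le Cry$ for some $r\ge1$. Compare $(g,\phi(0))$ with its average over $[0,t]$, where $t=\min(r,\beta)$. Equations (17) and (18), with the Schwarz and Jensen inequalities, give

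$$\mathbb E\,e^{(g,\phi(0))}\le e^{C(r+Tr^2)y^2}. \tag{19}$$

By the Poincaré inequality, (19) holds with $y=\|g\|$ if $g$ has mean zero on each square of a tiling of side $r$.

Say that a random vector $\Psi\in\mathbb R^d$ has variance bound $v$ if $\mathbb Ee^{(\zeta,\Psi)}\le e^{v|\zeta|^2/2}$ for all $\zeta$. Gaussian integration over $\zeta$ then yields

$$\mathbb E\,e^{t|\Psi|^2}\le(1-2tv)^{-d/2}\le e^{2tvd}\qquad(0\le4tv\le1). \tag{20}$$

Let $\Pi_r$ denote averaging over dyadic squares of side $r$. At fixed $\tau$, the integrand of $\frac13\sum_\Gamma U_B$ is the sum of the squared lengths of the following vectors, restricted to $\Gamma$. Their variance bounds come from (18) and (19).

| Vector | Dimension | Variance bound |
|---|---|---|
| $L^{-1}(\Pi_{r/2}-\Pi_r)\phi(\tau)$, for $r=2w,4w,\dots,L$ | $3\lvert\Gamma\rvert L^2/r^2$ | $C(r+Tr^2)/L^2$ |
| $m_B(\tau)-m_B(0)$ | $\lvert\Gamma\rvert$ | $C\beta/L^2$ |
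| $m_B(0)-m_{B'}(0)$ | $4\lvert\Gamma\rvert$ | $C(L^{-1}+T)$ |

There are $O(\ln L)$ vectors. Since $L\ge\beta$, each variance bound is at most $CT$. Apply Jensen's inequality in $\tau$, Hölder's inequality over the vectors, and (20). ∎

The next lemma shows that the anisotropy turns the local order toward axis 3.

**Lemma 6.** Put $\alpha=0.002$ and fix $w$ and $\lambda>0$. If $\Delta>0$ and $T$ are small enough, then for every $\Gamma$,

$$\mathbb E\exp\Big(-2\lambda\sum_{B\in\Gamma}A_B\Big)\le e^{-2\lambda\alpha|\Gamma|}.$$

*Proof.* Let $\mathcal K$ be the set of cells in $\Gamma$, and let a bar denote the average over $\mathcal K$. Let $\omega$ be the Gibbs state of $H$. Let $\nu$ be the state proportional to $\exp[-\beta H-2\lambda|\Gamma|\overline{(M^3_K)^2}]$. By the Feynman–Kac formula, minus the logarithm of the expectation in the lemma equals

$$S(\nu|\omega)+2\lambda|\Gamma|\,\overline{\nu((M^3_K)^2)},$$

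where $S(\nu|\omega)\ge0$ is the relative entropy. This quantity is at most $2\lambda|\Gamma|$, so $S(\nu|\omega)\le2\lambda|\Gamma|$. It suffices to show that $\overline{\nu((M^3_K)^2)}\ge\alpha$.

*Step 1: the length of $\mathbf M_K$.* Replace $\nu$ on each block of $\Gamma$ by an isotropic ground state of that block, keeping the marginal outside. The entropy falls by at most $|\Gamma|L^2\ln2$. By the variational principle for $\nu$, its mean isotropic energy per site in these blocks exceeds the block minimum by at most $C(L^{-1}+\Delta+T+\lambda TL^{-2})$. Consequently, for small $\Delta$ and $T$,

$$\overline{\nu(|\mathbf M_K|^2)}\ge0.008. \tag{21}$$

To see this, suppose (21) failed along a sequence with $\Delta,T\to0$, and hence $L\to\infty$. Average each state over the translations that move a cell of $\mathcal K$ to the origin. A subsequence converges to a $w\mathbb Z^2$-periodic state of minimal energy density with $\langle|\mathbf M_K|^2\rangle\le0.008$. By convexity, the same bound holds for large squares made of cells. The translation average of this state contradicts (16).

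*Step 2: the direction of $\mathbf M_K$.* Put $\Xi_K=(M^3_K)^2-(M^1_K)^2$. Choose the basis in which $\sigma^2$ is diagonal and $\sigma^3$ has nonnegative entries, as in the correlation inequalities of Ref. [24]. In this basis $R_e$, $I_e$ and $\Xi_K$ all have nonnegative entries. Regard $\sigma^2_x=1$ as a particle. The off-diagonal part of $-H$ moves particles with amplitude $2-\Delta$, and creates or removes neighboring pairs with amplitude $\Delta$. The operator $\Xi_K$ creates or removes one pair.

Fix $0<t\le1$, and let $H_K$ contain the bonds inside $K$. Between configurations whose particle numbers differ by $2k$, the entries of $e^{-tH_K}$ are comparable to $\Delta^k$, with constants depending only on $w$ and $t$. They vanish for odd differences. Hence, for $\varepsilon=c(w,t)\Delta$ with $c(w,t)$ small,

$$0\le(1-\varepsilon\Xi_K)e^{-tH_K}\le e^{-tH_K}\quad\text{entrywise}. \tag{22}$$

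Expand $\omega(\prod_{K\in\mathcal K}(1-\varepsilon\Xi_K))$ in marks. Call a cell *isolated* if no bond leaving it has a mark during $[0,t]$. For an isolated cell, the internal marks in this interval sum to $e^{-tH_K}$, so (22) lets us drop its factor $1-\varepsilon\Xi_K$. For the other cells, bound that factor entrywise in modulus by $1+\varepsilon\Xi_K$.

Now return to the basis of $\sigma^3$. Given the marks, inserting a product of Pauli matrices gives a trace of modulus at most $2^{\#\text{clusters}}$, because one spin still determines all spins of its cluster. Each factor $1+\varepsilon\Xi_K$ thus costs at most $1+2\varepsilon$. By Poisson domination,

$$\omega\Big(\prod_K(1-\varepsilon\Xi_K)\Big)\le\mathbb E(1+2\varepsilon)^{\#\text{non-isolated cells}}\le e^{Ctw\varepsilon|\mathcal K|}.$$

The variational principle and the Golden–Thompson inequality give $\nu(V)\le S(\nu|\omega)+\ln\omega(e^V)$ for Hermitian $V$. Take $V=\sum_K\ln(1-\varepsilon\Xi_K)$, and use $\ln(1-y)\ge-y-y^2$ for $|y|\le1/2$. We obtain

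$$\overline{\nu(\Xi_K)}\ge-Ctw-\varepsilon-\frac{2\lambda w^2}{\varepsilon L^2}\ge-0.001. \tag{23}$$

The last inequality holds on choosing first $t$ and then $\Delta$ small, since $L\ge1/\Delta$.

Finally, $\nu$ is invariant under rotations about axis 3 of the original frame. Therefore $3\nu((M^3_K)^2)=\nu(|\mathbf M_K|^2)+2\nu(\Xi_K)$, and (21) and (23) prove the lemma. ∎

*Proof of part (b).* Call a block *good* if $A_B>U_B+\alpha/4$. Writing $m_K(\tau)$ as the sum of $m_K(\tau)-m_B(\tau)$, $m_B(\tau)-m_B(0)$ and $m_B(0)$ shows that a good block satisfies

$$m_B(0)^2>\frac{\alpha}{12}+\sum_{B'\sim B}\big[m_B(0)-m_{B'}(0)\big]^2.$$

In particular, it has the same sign as all its neighbors.

Fix a large $\lambda$. Choose $w$ large and then $c,\Delta_0$ small, so that both lemmas apply and the bound in Lemma 5 is at most $e^{\lambda\alpha|\Gamma|}$. This can be done for all $T\le c/\ln(1/\Delta)$ at once, because $T\ln L\le T\ln(2/\Delta)+T\ln(1/T)$. The Markov and Schwarz inequalities give

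$$\mathbb P(\text{no block of }\Gamma\text{ is good})\le\mathbb E\exp\Big[\lambda\sum_{B\in\Gamma}(U_B+\alpha/4-A_B)\Big]\le e^{-\lambda\alpha|\Gamma|/4}.$$

The usual Peierls count now applies, including contours that wind around the torus. If $\lambda$ is a sufficiently large absolute constant, any two given blocks are joined by a path of good blocks with probability at least $1-\alpha/100$. On that event, $m_B(0)m_{B'}(0)\ge\alpha/12$. Hence $\mathbb E\,m_B(0)m_{B'}(0)\ge\alpha/20=10^{-4}$ for all $B,B'$. Averaging over pairs of blocks proves (b). ∎

## IV. Summary

The Néel temperature of the spin-1/2 square-lattice antiferromagnet is of order $1/\ln(1/\Delta)$ at small easy-axis anisotropy. For $0<\Delta\le\Delta_0$, order holds on the whole interval $0<T\le c/\ln(1/\Delta)$, with a uniform lower bound on the order parameter. This excludes both a threshold anisotropy below which order disappears and a disordered phase at the lowest temperatures for small $\Delta$. The threshold found in Ref. [2] is thus an artifact of the approximations.

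The upper bound does not use the computer-assisted input. It also bounds the Curie temperature of the ferromagnet. At $\Delta=0$ it shows that correlations decay beyond a length $e^{C(1+\beta)}$, which is the predicted order of growth [4].

We have not determined the constant in (2). The uniqueness and universality class of the transition between the two bounds, and the phase diagram at intermediate $\Delta$, are also not settled here.
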